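\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf l}
\newcommand{\cc}{\mathsf c}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lessapprox}
\newcommand{\com}{\operatorname{com}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Global Well-Posedness and Ergodicity of Stochastic Chemorepulsion with White Noise in Dimensions Two and Three}
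\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the chemorepulsion equation with quadratic sensitivity and additive space-time white noise on the two- and three-dimensional torus, where it is a singular SPDE. We prove that the renormalised equation has a unique global solution which comes down from infinity. Its law converges exponentially fast in total variation, uniformly in the initial datum, to a unique invariant measure. Together with the one-dimensional result of Chevyrev, Hambly and Mayorcas, this covers every subcritical dimension. In dimension three the large field problem is critical, and the a priori bound rests on the sign of a logarithmic counterterm.
\end{abstract}

\section{Introduction}
This paper concerns the global behaviour, for $d\in\{2,3\}$, of the SPDE
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu-\Delta u=\chi\nabla\cdot(u^2\nabla\rho_u)+\xi,&\text{on }\R_+\times\T^d,\\
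-\Delta\rho_u=u-\bar u,&\text{on }\T^d,\\
u|_{t=0}=\zeta,&\text{on }\T^d.
\end{cases}
\end{equation}
Here $\T^d=\R^d/\Z^d$, $\chi>0$, $\bar u$ is the spatial mean, and $\xi$ is a space-time white noise with its spatial mean removed.

Without noise, \eqref{eq:main} is a Keller--Segel model for cells that move away from a chemical they produce, and its solutions are global \cite{LX}. Chevyrev, Hambly and Mayorcas \cite{CHM} introduced the stochastic model and proved global well-posedness and exponential ergodicity for $d=1$, where $u$ is a continuous function. They observed that power counting is subcritical for $d<4$, and they left global well-posedness open already for $d=2$. For a related singular Keller--Segel equation on $\T^2$, a local theory was developed by Martini and Mayorcas \cite{MM}. We know of no earlier global result for \eqref{eq:main} with $d\ge2$.

Global bounds for singular SPDEs are best understood in the presence of a local superlinear damping \cite{MW,MoW,TW,CG}. For transport nonlinearities they are known for the two-dimensional Navier--Stokes equations \cite{HR,HZ} and for one-dimensional Burgers and KPZ equations \cite{GP,ZZZ,Ji}. Neither group of results applies here. With $b=\nabla\rho_u$, the nonlinearity contains the damping $-u^3$, but also the term $b\cdot\nabla u^2$, whose coefficient is nonlocal and as large as $u$. For $d=3$ the solution has regularity just below $-1/2$, as in the KPZ--Burgers equation. If $|b|\approx B$, perturbation theory is valid only on lengths below $B^{-2}$, where $u$ fluctuates by an amount of order $B$. Thus, in contrast to the setting of \cite{CG}, the noise does not become negligible at large fields.

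Our proof combines two estimates. The first concerns the Coulomb energy $\frac12\int|b|^2$, formally dissipated at rate $\int u^2|b|^2$. Renormalisation destroys the sign of $u^2$. For $d=3$ we show that, in an averaged sense, the renormalised square is bounded below by $c|b|^2\log|b|-C|b|^2$, up to lower order terms, with $c>0$. The second estimate shows that $u$ decays whenever $b$ is much smaller than $u$. It uses Kruzhkov entropies centred at reference solutions, which are built in frames moving with the local transport velocity. The two estimates have overlapping ranges, and together they give a bound independent of the initial datum.

Several ingredients come from elsewhere. We use paracontrolled calculus \cite{GIP,GP}, two-time objects in the spirit of the random operators of \cite{GKO}, and the spectral gap approach to stochastic estimates \cite{LOTT,HS}. Entropies centred at special solutions go back to \cite{Kr,AP}, and scales depending on the size of the solution appear in \cite{MoW,HR}. Lemma~\ref{lem:boch} uses a weighted Hessian identity familiar from the $p$-Laplacian, see \cite{CM}. Coupling by an adapted shift of the noise is classical; see \cite{HM} for singular SPDEs. We do not treat higher powers of $u$, and we do not seek sharp tails or a sharp rate of coming down from infinity.

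Sections~\ref{sec:she} and~\ref{sec:lwp} contain the stochastic objects and the local theory. Section~\ref{sec:ap} proves the a priori bound and global existence, and Section~\ref{sec:inv} proves ergodicity. The appendices contain the analytic tools and the stochastic estimates.

\subsection{Notation}
We write $\cB^s_p=B^s_{p,\infty}$ with norm $\|\cdot\|_{s,p}$, and $\cC^s=\cB^s_\infty$ with norm $\|\cdot\|_s$. The supremum norm is $\|\cdot\|_\infty$. The closure in $\cC^s$ of the smooth functions with mean $\mfm$ is $\cC^s_\mfm$. The Littlewood--Paley blocks are $\Delta_j$, Bony's decomposition is $fg=f\prec g+f\circ g+f\succ g$, and ${\succeq}={\succ}+\circ$. We set $P_t=e^{t\Delta}$ and $K=\nabla(-\Delta)^{-1}$, with $K1=0$, and
\[
\cJ_if(t)=\int_{-\infty}^t\partial_iP_{t-s}f_s\dd s,\qquad \cJ^0_if(t)=\int_0^t\partial_iP_{t-s}f_s\dd s .
\]
Repeated coordinate indices are summed. A family of events holds \emph{with overwhelming probability} (w.o.p.) if the complements have probability $O(\eps^n)$ for every $n$ as $\eps\to0$.

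\subsection{Main Results}
Fix $d\in\{2,3\}$, $\chi>0$, $\mfm\in\R$, $\delta=1/100$ and $\alpha=-1/2-\delta$. Let $\varrho$ be a smooth radial mollifier supported in the unit ball, and let $\xi_\eps=\varrho_\eps*\xi$ be the spatial mollification of $\xi$. Let $u_\eps$ solve
\begin{equation}\label{eq:reg}
\partial_tu_\eps-\Delta u_\eps=\chi\nabla\cdot\Big(\big(u_\eps^2-C_\eps+c_\eps|\nabla\rho_{u_\eps}|^2\big)\nabla\rho_{u_\eps}\Big)+\xi_\eps,\qquad u_\eps|_{t=0}=\zeta .
\end{equation}
The constants are given in \eqref{eq:const}, and their finite parts are arbitrary. For $d=2$, $C_\eps\asymp\log(1/\eps)$ and $c_\eps=0$. For $d=3$, $C_\eps\asymp1/\eps$ and $c_\eps\asymp\log(1/\eps)$. Solutions of the limiting equation are defined in Section~\ref{sec:lwp}.

\begin{theorem}[Global Well-Posedness]\label{th:gwp}
Almost surely, for every $\zeta\in\cC^\alpha_\mfm$ the renormalised equation \eqref{eq:main} has a unique global solution $u(\zeta)\in C(\R_+;\cC^\alpha_\mfm)$. It is the limit in probability of $u_\eps$, locally uniformly in time. There is $C_*<\infty$ such that, for every $q<\infty$,
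\begin{equation}\label{eq:cdfi}
\sup_{s\ge0}\E\Big[\sup_{\zeta\in\cC^\alpha_\mfm}\ \sup_{0<t\le1}\big(t^{C_*}\|u_{s+t}(\zeta)\|_\alpha\big)^q\Big]<\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Exponential Ergodicity]\label{th:erg}
The Markov process $u$ has a unique invariant probability measure $\nu$ on $\cC^\alpha_\mfm$. The norm $\|\cdot\|_\alpha$ has all moments under $\nu$, and there are $c,C>0$ such that
\[
\sup_{\zeta\in\cC^\alpha_\mfm}\|\mathrm{Law}(u_t(\zeta))-\nu\|_{\mathrm{TV}}\le Ce^{-ct},\qquad t\ge0 .
\]
\end{theorem}

Replacing $u$ by $\chi^{1/2}u$ moves $\chi$ into the amplitude of the noise, which affects only constants. We therefore write the proofs for $\chi=1$.

\section{Stochastic Heat Equation}\label{sec:she}
Extend $\xi$ to all times, and let $X$ be the stationary mean-free solution of $(\partial_t-\Delta)X=\xi_\eps$. Put $\cc_0=\E X^2$ and
\[
V=KX,\quad W=X^2-\cc_0,\quad Y_i=\cJ_iW,\quad Z_i=XY_i,\quad S=\cJ\cdot(VW)-V\cdot Y .
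\]
For $\Theta\in\{X,W\}$ and $s<t$, put $T^\Theta_{s,t}=(\nabla P_{t-s}\Theta_s)\circ X_t$. The \emph{enhanced noise} $\bX_\eps$ consists of the following objects $\Xi$, listed with their degrees $|\Xi|$:
\[
\begin{array}{r|l}
-1&W\\
-1/2&X,\quad Z,\quad V\circ W,\quad T^W\\
0&Y,\quad V\circ X,\quad T^X,\quad Y_iY_j-\cc_1\delta_{ij},\quad \cJ_iZ_j\circ X-\cc_2\delta_{ij},\\
&S\circ X-\cc_3,\quad V_i\circ Z_j-\cc_4\delta_{ij},\quad K_iY_j\circ W-\cc_5\delta_{ij}\\
1/2&V,\quad S,\quad \cJ_iZ_j
\end{array}
\]
For $d=3$ the constants $\cc_1,\dots,\cc_5$ are chosen to centre the objects. This is possible because the law of $X$ has the symmetries of the cube, which also make the objects with one vector index centred. For $d=2$ we take $\cc_1=\dots=\cc_5=0$. We set
\begin{equation}\label{eq:const}
C_\eps=\cc_0+2\cc_3+2(d+1)\cc_4+\cc_5+\mathsf a,\qquad c_\eps=-\cc_1-4\cc_2+\mathsf b ,
\end{equation}
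where $\mathsf a,\mathsf b\in\R$ are arbitrary, except that $\mathsf b=0$ if $d=2$.

Fix a small $\kappa>0$ and a compact time interval. The norm $\|\bX_\eps\|$ is the sum of the norms $\sup_t\|\Xi_t\|_{|\Xi|-\kappa}$, of $\sup_{0<t-s\le1}(t-s)^{1-\kappa/3}\|\Xi_{s,t}\|_{|\Xi|-\kappa}$ for the two-time objects, and of the $1/8$-H\"older norm of $t\mapsto V_t\in L^\infty$.

\begin{proposition}\label{prop:noise}
For every small $\kappa>0$ there are $\delta_1>0$ and a limit $\bX$ such that, for all $q<\infty$,
\[
\sup_\eps\E\|\bX_\eps\|^q<\infty,\qquad \E\|\bX_\eps-\bX\|^q\lesssim\eps^{2\delta_1q}.
\]
The moment bounds for $X$, $W$, $V\circ W$ and $T^W$ hold uniformly in $M\ge0$ if $X$ is replaced by the stationary solution of $(\partial_t-\Delta+M^2)X=\xi_\eps$.
\end{proposition}
\begin{proof}See Appendix~\ref{app:B}.\end{proof}

At fixed $\eps$, each object has norm at most $\eps^{-C}$ in $\cC^{|\Xi|+1}$, w.o.p. By interpolation, w.o.p.,
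\begin{equation}\label{eq:crude}
\|\Xi\|_{|\Xi|+20\kappa}\le\eps^{-C\kappa}\quad\text{for all }\Xi,\qquad |\cc_1|+\dots+|\cc_5|\le\eps^{-C\kappa}.
\end{equation}
Here $C$ does not depend on $\kappa$, and the two-time objects keep their time weights. For $d=2$ we also have $\|X\|_\infty+\|W\|_\infty\le\eps^{-C\kappa}$ w.o.p.

\begin{lemma}[Sign of the Counterterm]\label{lem:sign}
Let $d=3$. Then $\cc_0=c_\varrho/\eps+O(1)$ with $c_\varrho>0$. There is $c>0$ such that, for $0<\eps\le\ell\le1$,
\[
c\log(1/\ell)-C\le c_\eps-c_{\eps/\ell}\le C\log(1/\ell)+C .
\]
\end{lemma}
\begin{proof}
The first claim holds because $2\cc_0$ is the value at $0$ of the Green function convolved twice with $\varrho_\eps$, and the Green function equals $(4\pi|x|)^{-1}$ up to a smooth term near $0$.

For $p,q\in2\pi\Z^3\setminus\{0\}$ put $\sigma_p=|\hat\varrho(\eps p)|^2/(2|p|^2)$, $s=|p|^2+|q|^2$ and $x=p\cdot q$. Then $|p|^2+|q|^2+|p+q|^2=2(s+x)$. Wick's formula and the time integrals give
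\[
\cc_1=\frac13\sum_{p+q\ne0}\frac{\sigma_p\sigma_q}{s+x},\qquad \cc_2=-\frac16\sum_{p+q\neq0}\frac{\sigma_p\sigma_q}{s+x}\,\frac{p\cdot(p+q)}{|p|^2}.
\]
We symmetrise in $p\leftrightarrow q$, add the summable terms with $p+q=0$, and then symmetrise in $q\to-q$:
\[
-\cc_1-4\cc_2=\frac13\sum_{p+q\ne0}\frac{\sigma_p\sigma_q}{s+x}\Big(1+\frac{xs}{|p|^2|q|^2}\Big)=\frac13\sum_{p,q}\sigma_p\sigma_q\frac{s\,\sin^2\angle(p,q)}{s^2-x^2}+O(1).
\]
All terms of the last sum are nonnegative, and $|x|\le s/2$. Without the mollifier, each large dyadic shell $|p|\vee|q|\asymp2^j$ contributes an amount between two positive constants. Replacing the mollifier by the sharp cut-off $|p|\vee|q|\le1/\eps$ therefore changes the sum by $O(1)$, and the claim follows.
\end{proof}

The two-time objects let us treat resonances without any time regularity of the coefficient.

\begin{lemma}\label{lem:two}
Let $r=t-s\in(0,1]$.
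\begin{enumerate}
\item[(i)] For $\gamma\in(4\kappa,1)$ and $p\in[1,\infty]$,
\[
\|\nabla P_r(f\prec X_s)\circ X_t-fT^X_{s,t}\|_{\gamma-4\kappa,p}\lesssim r^{-1+\kappa}\|\bX_\eps\|^2\|f\|_{\gamma,p}.
\]
\item[(ii)] If \eqref{eq:crude} holds, then $y=\nabla P_r(f\prec W_s)$ satisfies
\[
\|y\|_{18\kappa}+\|X_ty\|_{-1/2+18\kappa}\le\eps^{-C\kappa}r^{-1+\kappa/3}\|f\|_{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use the identity
\[
\nabla P_r(f\prec\Theta_s)\circ X_t=fT^\Theta_{s,t}+\com(f,\nabla P_r\Theta_s,X_t)+([\nabla P_r,f\prec]\Theta_s)\circ X_t
\]
with \eqref{eq:com} and \eqref{eq:mult}. For (i), $\nabla P_rX_s$ in $\cC^{1/2-3\kappa}$ and the commutator in $\cB_p^{\gamma+1/2-3\kappa}$ both cost $r^{-1+\kappa}$. For (ii), $\nabla P_rW_s$ and $y$ in $\cC^{18\kappa}$, and the commutator in $\cC^{1/2}$, cost at most $r^{-1+\kappa}$. The paraproducts of $y$ with $X_t$ are controlled by $\|y\|_{18\kappa}$.
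\end{proof}

\section{Local Well-Posedness}\label{sec:lwp}
Write $u=X+w$, $g=Kw$ and $b=\nabla\rho_u=V+g$. Allowing an extra mean-free force $e$, equation \eqref{eq:reg} becomes
\begin{equation}\label{eq:w}
\partial_tw-\Delta w=\nabla\cdot J+e,\qquad J=(u^2-C_\eps+c_\eps|b|^2)b .
\end{equation}
Its mild form is $w=f+\cJ^0\cdot J$, where $f_t=P_tw_0+\int_0^tP_{t-s}e_s\dd s$. In this section $\kappa\ll\delta$ is fixed. Setting $v=w-b\cdot Y$, we have
\begin{align}
J&=VW+g\prec W+2(bb_j)\prec Z_j+A\prec X+F,\label{eq:J}\\
A&=2bv,\label{eq:A}\\
F&=Kw\succeq W+2(bb_j)\succeq Z_j+2(bv)\succeq X\notag\\
&\qquad+b\big[(b\cdot Y)^2+2v\,b\cdot Y+v^2+\cc_0-C_\eps+c_\eps|b|^2\big].\label{eq:F}
\end{align}
Define $v^\sharp$ by $v=S+2(b_ib_j)\prec\cJ_iZ_j+\cJ^0\cdot(A\prec X)+v^\sharp$. We expand the resonances in $F$ by
\begin{align*}
Kw\circ W&=b_j(KY_j\circ W)+\com(b_j,KY_j,W)+(Kw-b_j\prec KY_j)\circ W,\\
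v\circ X&=S\circ X+2b_ib_j(\cJ_iZ_j\circ X)+2\com(b_ib_j,\cJ_iZ_j,X)+\cJ^0\cdot(A\prec X)\circ X+v^\sharp\circ X .
\end{align*}
We also apply the Leibniz rule \eqref{eq:leib} to $(bb_j)\circ Z_j$ and $(bv)\circ X$, write $b=V+g$ in $b\circ Z$ and $b\circ X$, and apply Lemma~\ref{lem:two}(i) to the term containing $A$. The expectations produced in this way add up to
\[
b\big[\cc_5+2(d+1)\cc_4+2\cc_3+(\cc_1+4\cc_2)|b|^2\big],
\]
and they cancel against \eqref{eq:const}. Thus $F$ is expressed through $\bX_\eps$, $\mathsf a$ and $\mathsf b$ alone, and the same formula makes sense for $\bX$.

Given a triple $(g,A,F)$, put $b=V+g$, define $J$ by \eqref{eq:J}, and set $w=f+\cJ^0\cdot J$ and $v=w-b\cdot Y$. Let $\Psi(g,A,F)$ consist of $Kw$ and the right-hand sides of \eqref{eq:A} and \eqref{eq:F}. A \emph{local solution} is the function $w$ associated with a fixed point of $\Psi$.

\begin{proposition}[Local Well-Posedness]\label{prop:lwp}
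There is $C_0$ with the following property. Let $L\ge2$ and $\sigma\le L^{-C_0}$, and suppose that each of
\[
\|\bX\|,\qquad\|w_0\|_\alpha,\qquad\sigma\sup_t\|e_t\|_\alpha
\]
is at most $L$. Then $\Psi$ is a contraction on the unit ball of the norm \eqref{eq:norm} below. The local solution satisfies, for $0<t\le\sigma$,
\begin{equation}\label{eq:loc}
\|w_t-f_t\|_\alpha\le1,\qquad\|b_t\|_\infty+\|w_t-b_t\cdot Y_t\|_\infty\le t^{-1}.
\end{equation}
Moreover $w-f\in C([0,\sigma];\cC^\alpha)$ is a Lipschitz function of $(\bX,w_0,\sigma e)$, in the norms above, with constant $\sigma^{1/20}$. The same holds for $\bX_\eps$, in which case $w$ is the classical solution of \eqref{eq:w}.
\end{proposition}
\begin{proof}
We use the norm
\begin{equation}\label{eq:norm}
\sup_{0<s<t\le\sigma}\Big[t^{2\delta}\|g_t\|_{1/2+\delta}+s^{2\delta}\Big(\frac s{t-s}\Big)^{1/3}\|g_t-g_s\|_\infty+t^{1/3}\|A_t\|_\delta+t^{2/3}\|F_t\|_{-\delta}\Big].
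\end{equation}
In this proof, $\lesssim$ hides powers of $L$, and $(g,A,F)$ lies in the unit ball. Applying \eqref{eq:heat} to each term of \eqref{eq:J} gives
\[
\|w_t-f_t\|_\alpha\lesssim t^{1/12},\qquad\|w_t\|_\gamma\lesssim t^{-(\gamma-\alpha)/2}\quad(\alpha\le\gamma\le-2\kappa).
\]
Hence $\|Kw_t\|_{1/2+\delta}\lesssim t^{-\delta}$. Writing $w_t-w_s$ as $(P_{t-s}-1)w_s$ plus an integral over $[s,t]$ gives
\[
\|Kw_t-Kw_s\|_\infty\lesssim\|w_t-w_s\|_{-1+\kappa}\lesssim((t-s)/s)^{1/3}.
\]
Next,
\begin{align*}
v^\sharp={}&f-P_t(\cJ\cdot(VW))_0+\big[\cJ^0\cdot(g\prec W)-g_j\prec Y_j\big]-g_j\succeq Y_j\\
&+2\big[\cJ^0_i((b_ib_j)\prec Z_j)-(b_ib_j)\prec\cJ_iZ_j\big]+\cJ^0\cdot F .
\end{align*}
Lemma~\ref{lem:time}(i) applies to the first bracket with $(\gamma,\gamma')=(1/2+\delta,1/3)$, and to the second with $(1/4,1/8)$. We obtain
\[
\|v_t^\sharp\|_\gamma\lesssim t^{-1/4-\delta-\gamma/2}\quad(0<\gamma\le\tfrac{1+\delta}2),\qquad\|v_t\|_\gamma\lesssim t^{-1/4-\delta-\gamma/2}\quad(0<\gamma\le\tfrac{1-\delta}2).
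\]
In particular $\|2b_tv_t\|_\delta\lesssim t^{-1/4-4\delta}$. By \eqref{eq:mult} and $w-b_j\prec Y_j=v+b_j\succeq Y_j$, we also have $\|Kw-b_j\prec KY_j\|_{5/4}\lesssim t^{-3/8-\delta}$. Every term in the expansion of \eqref{eq:F} is now covered by \eqref{eq:bony}, \eqref{eq:com} or Lemma~\ref{lem:two}(i), and has norm $\lesssim t^{-1/2-10\delta}$ in $\cC^{-\delta}$.

Thus $\Psi(g,A,F)$ has norm $\lesssim\sigma^\delta$. The map $\Psi$ is polynomial in $(g,A,F,\bX,w_0,e)$, so the same estimates hold for differences. All claims follow once $C_0$ is large. For $\bX_\eps$, the expansions above are identities between functions, so a fixed point solves \eqref{eq:w}.
\end{proof}

A \emph{solution} of the renormalised equation is a process $u=X+w$, where $w$ is a concatenation of local solutions with $e=0$ and $w_0=\zeta-X_0$. By Propositions~\ref{prop:noise} and~\ref{prop:lwp}, any solution is the limit of $u_\eps$ on compact subintervals of its interval of existence. The convergence is almost sure along $\eps=2^{-n}$, simultaneously for all $\zeta$. Hence the solution is unique, and it depends only on $\zeta$ and on the noise at positive times. It can be continued as long as $\|w\|_\alpha$ stays bounded.

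We shall twice use the following \emph{steering} step. Let $w$ be a local solution with noise $\bX$ and no force. Let $w'$ be one with noise $\bX'$ and force $e_t=\sigma^{-1}P_tD$, where $D=w_0-w_0'$. Then $f_t-f_t'=(1-t/\sigma)P_tD$. For $\sigma^{1/20}\le1/8$, Proposition~\ref{prop:lwp} gives
\begin{equation}\label{eq:steer}
\|w_\sigma-w'_\sigma\|_\alpha\le\tfrac14\|D\|_\alpha+\|\bX-\bX'\|,\qquad\sup_{t\le\sigma}\|w_t-w_t'\|_\alpha\le2\|D\|_\alpha+\|\bX-\bX'\| .
\end{equation}

\section{A Priori Estimate and Global Well-Posedness}\label{sec:ap}
The main estimate concerns the regularised equation. It is transferred to the limit in Section~\ref{sec:transfer}.

\begin{theorem}[A Priori Bound]\label{th:ap}
Let $\delta_0\in(0,1/10)$ and $R_0=\eps^{-\delta_0}$. The following holds w.o.p. Let $[s_0,s_1]\subset[0,3]$, and let $w$ be a continuous solution of \eqref{eq:w} on $[s_0,s_1]$ with mean $\mfm$ and force $e=\nabla\cdot G$. If $\|G\|_\infty\le1$ and $\|w\|_\infty\le\eps^{-1/10}$, then
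\[
\|w_t\|_\infty\le\big(R_0/(t-s_0)\big)^{600},\qquad s_0<t\le s_1 .
\]
\end{theorem}

\subsection{Scales}
From now until Section~\ref{sec:transfer}, $G$ is included in $J$ and $\eps$ is small. We write $A\la B$ for $A\le\eps^{-C\kappa}B$ with $C$ independent of $\kappa$, and $s+$ for $s+10\kappa$. We choose $\kappa$ so small that each such factor $\eps^{-C\kappa}$ is at most $R_0^{10^{-5}}$. Constants in $\lesssim$ may depend on $\kappa$, but not on $\eps$ or $w$.

The proof uses auxiliary copies of the enhanced noise, whose number is polynomial in $1/\eps$. We work on the event where \eqref{eq:crude}, the elementary Gaussian bounds stated below, and the averaging bound \eqref{eq:lln} hold for all of them. This event does not depend on $w$, and it holds w.o.p.

Define
\[
\tau(t)=\min\Big\{\frac{t-s_0}2,\ R_0^{-1.999},\ \min_{s\in[s_0,s_1]}\big(|t-s|+\|w_s\|_\infty^{-1.999}\big)\Big\},\qquad\sR=\tau^{-1/1.999}.
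\]
Then $\sR(t)\ge R_0\vee\|w_t\|_\infty$. Since $\tau$ is $1$-Lipschitz, $\sR(s)\asymp\sR(t)$ for $|s-t|\le2\tau(t)/3$. We call $t$ a \emph{contact time} if $\sR(t)=\|w_t\|_\infty$, and \emph{admissible} if $t\ge s_0+\eps^{1/5}$. At admissible times $\sR\le\eps^{-1/9}$. If $t$ is a contact time, all times in $[t-2\tau(t)/3,t]$ are admissible.

Since $|J|\le\eps^{-2}$, Duhamel's formula gives
\begin{equation}\label{eq:hol}
\|w_t\|_{3/4}\le\eps^{-3}\qquad(t\ge s_0+\eps).
\end{equation}

For $d=3$, \emph{rescaling by a dyadic number $N$} means dilating space by $N$ and time by $N^2$, dividing $u,w,X,b,g$ by $N^{1/2}$, and dividing $J$ by $N^{3/2}$. We keep the same letters. The equation keeps its form, with $C_\eps/N$ and $\cc_0/N$ in place of $C_\eps$ and $\cc_0$. With $V=KX$ on the dilated torus, we have $b=N^{-1}V+g$. The bounds \eqref{eq:crude} for $X$, $W$ and $T^W$ persist, hence so does Lemma~\ref{lem:two}(ii). Low frequencies give
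\[
\|V\|_{1/2+}+\|V\succeq W\|_{-1/2+}\la N^{1/2}.
\]
Here we use that regrouping the low blocks changes a paraproduct only by products of low frequency parts.

\begin{lemma}[Slow Variation of the Drift]\label{lem:slow}
Let $t$ be admissible and $R=\sR(t)$. Then
\begin{equation}\label{eq:dtg}
\|g_t\|_{1+}\la R,\qquad\|\Delta_j\partial_tg_t\|_\infty\la(1+\|g_t\|_\infty)R^2+2^jR .
\end{equation}
On a parabolic ball of radius $r\in[\eps,R^{-1.0005}]$ centred at time $t$, we therefore have
\begin{equation}\label{eq:osc}
\operatorname{osc}g\la Rr+(1+\|g_t\|_\infty)R^2r^2 .
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows by interpolating $\|w_t\|_\infty\le R$ with \eqref{eq:hol}. Since $\partial_tg=\Delta g+K\nabla\cdot J$, the second follows from
\begin{equation}\label{eq:flux}
\|\Delta_jJ_t\|_\infty\la(1+\|g_t\|_\infty)(R^2+2^j).
\end{equation}
For $d=2$ this is immediate from $|X|+|W|\la1$.

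For $d=3$, rescale by $N\asymp R^2\eps^{-C'\kappa}$, with $C'$ a large numerical constant. Let $\beta_s$ be $N^{-1/2}$ times the unscaled value of $1+\|g_s\|_\infty$. For times $s$ near $t$ we have
\[
\|w_s\|_\infty\le1,\qquad\|b_s\|_{1/2+}+\|b_s\succeq W_s\|_{-1/2+}\la\beta_s\lesssim\eps^{C'\kappa/2}.
\]
Put $\Gamma_s=\|X_sw_s\|_{-1/2+}$ and $J'=J-b\prec W$. Expanding $u^2$ gives $\|J_s'\|_{-1/2+}\la\beta_s(1+\Gamma_s)$. Now write
\[
w_s=P_1w_{s-1}+\int_0^1\nabla\cdot P_r(b\prec W)_{s-r}\dd r+\int_0^1\nabla\cdot P_rJ'_{s-r}\dd r .
\]
We multiply by $X_s$, using Lemma~\ref{lem:two}(ii) for the middle term and $\cC^{1/2}$ bounds for the other two. For large $C'$ this yields
\[
\Gamma_s\le\eps^{-C\kappa}+\eps^\kappa\sup_{[s-1,s]}\Gamma .
\]
By \eqref{eq:hol}, $\Gamma\le\eps^{-C}$. Iterating $O(1/\kappa)$ times uses an unscaled time $O(N^{-2})\ll\tau(t)$ and gives $\Gamma_t\la1$. Hence $\|J_t\|_{-1}\la\beta_t$, which is \eqref{eq:flux}.

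For \eqref{eq:osc}, use the bound on $\partial_tg$ for $2^j\le1/r$ and the bound on $g$ for the other blocks. This proves \eqref{eq:osc} with the supremum of $\|g_s\|_\infty$ over the time interval in place of $\|g_t\|_\infty$. Since $R^2r^2\le R^{-0.001}$, the supremum can be absorbed.
\end{proof}

\subsection{The Entropy Estimate}
\begin{proposition}\label{prop:peak}
If $t$ is a contact time, then
\[
\int_{t-2\tau(t)/3}^t\frac{\|g_s\|_\infty^5}{\sR(s)}\dd s\gtrsim\sR(t)^{0.199}.
\]
\end{proposition}

Let $R=\sR(t)$ and $I=[t-\tau(t)/2,t]$. Suppose $\|g_s\|_\infty\ge R^{0.64}$ for some $s\in I$. By \eqref{eq:osc}, half of this lower bound persists for a time $\gtrsim R^{-2.001}$ before $s$, and the proposition follows. It remains to derive a contradiction from
\begin{equation}\label{eq:smallb}
\|g\|_\infty\le R^{0.64}\quad\text{on }I.
\end{equation}
Note that $\|w\|_\infty\le2R$ on $I$. The equation is invariant under a change of sign of $u$, $\xi$, $G$ and $\mfm$, so we may assume $\max w_t=R$.

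\begin{lemma}[Reference Solutions]\label{lem:ref}
Assume \eqref{eq:smallb}. For $a\in[R/2,3R]$ there are bounded fields $y^a,H^a,G^a$ on $I\times\T^d$, with $y^a$ continuously differentiable in $a$, such that
\begin{gather*}
(\partial_t-\Delta)y^a=\nabla\cdot\Big(b\big(2ay^a+(y^a)^2-\cc_0\big)+G^a\Big)+\xi_\eps,\\
|G^a|+R^2|H^a|\le R^{1.96},\qquad|y^a-X|+|y^a-\nabla\cdot H^a|\le R^{0.995},\qquad|\partial_ay^a|\le\tfrac12 .
\end{gather*}
\end{lemma}
\begin{proof}
For $d=2$ take $y^a=X$, $H^a=0$ and $G^a=-b(2aX+W)$.

Let $d=3$. Rescale by a dyadic $M\asymp R^{1.3}$, so that $a\asymp R^{0.35}$. Put $\gamma=2aP_1g$. By \eqref{eq:dtg} and \eqref{eq:smallb},
\begin{equation}\label{eq:gam}
\begin{gathered}
\|b\|_{1/2+}+\|\partial_a\gamma\|_{C^2}\la R^{-0.01},\qquad|\gamma|\lesssim R^{0.34},\\
|\nabla\gamma|+|\nabla^2\gamma|\la R^{-0.6},\qquad|\partial_t\gamma|+\|2ab-\gamma\|_{1/2+}\la R^{-0.26}.
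\end{gathered}
\end{equation}

\emph{Moving frames.} For $n\in\Z^3$ with $|n|\le R$, let $\mathcal L_n=\partial_t-\Delta-n\cdot\nabla+1$. Its Schauder estimates are uniform in $n$. Let $X^n$ be the stationary solution of $\mathcal L_nX^n=\xi_\eps$, and put $V^n=KX^n$ and $W^n=(X^n)^2-\cc_0$.

The law of the noise is invariant under Galilean transformations. Hence, in the moving frame, $X^n$ is the rescaled massive field of Proposition~\ref{prop:noise}. Its variance differs from $\cc_0$ by $O(1)$, and $V^n$ has variance $O(1)$. So \eqref{eq:crude} and Lemma~\ref{lem:two}(ii) hold for these fields, and $\|V^n\|_{1/2+}\la1$.

We have $\mathcal L_n(X^n-X^m)=(n-m)\cdot\nabla X^m$, the same identity for $V^n-V^m$, and $\mathcal L_n(X^n-X)=n\cdot\nabla X-X$. Therefore
\begin{equation}\label{eq:frames}
\|X^n-X^m\|_{1/2}+\|V^n-V^m\|_{3/2}\la|n-m|,\qquad\|X^n-X\|_{1/2}\la1+|n| .
\end{equation}
In particular $b-M^{-1}V^n=g+M^{-1}(V-V^n)$ has norm $\la1$ in $\cC^{1+}$. Hence $\|b\succeq W^n\|_{-1/2+}\la1$.

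\emph{Construction.} Take $\vt,\tilde\vt\in C_c^\infty(\R^3)$ with $\vt\ge0$, $\sum_n\vt(\cdot-n)=1$, and $\tilde\vt=1$ on the support of $\vt$. Put
\[
\vt_n=\vt(\gamma-n),\qquad\Gamma_n=\tilde\vt(\gamma-n)(2ab-n).
\]
Then $\|\Gamma_n\|_{1/2+}\lesssim1$, and sums over $n$ weighted by $\vt_n$ have boundedly many terms at each point. With zero data at the start of $I$, we solve the linear system
\begin{gather*}
\mathcal L_nH^n_1=b\prec W^n,\qquad\mathcal L_nH^n_2=b\succeq W^n+\Gamma_nX^n+2bX^nq^n,\\
H^n=-V^n+H^n_1+H^n_2,\qquad\mathsf r=\sum_m\nabla\vt_m\cdot H^m,\qquad q^n=\nabla\cdot(H^n_1+H^n_2)+\mathsf r .
\end{gather*}
The Schauder estimate and Lemma~\ref{lem:two}(ii) give $\|H^n_1\|_{1+}+\|X^n\nabla\cdot H^n_1\|_{-1/2+}\la1$. The equations for the $H_2^n$ form a contraction in the norm $\sup_{n,t}\|H^n_2\|_{3/2}$. Indeed, $\|bX^n\|_{-1/2+}\la R^{-0.01}$, so the contraction constant is $\la R^{-0.01}$. We obtain
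\[
\|H^n_2\|_{3/2}+|H^n|+|q^n|\la1,\qquad|\mathsf r|\la R^{-0.6}.
\]
The system depends on $a$ only through $\Gamma_n$ and $\vt_m$. Differentiating it and using \eqref{eq:gam} gives $\|\partial_aH^n_2\|_{3/2}+|\partial_aq^n|\la R^{-0.01}$. Define
\[
H=\sum_n\vt_nH^n,\qquad y=\nabla\cdot H=\sum_n\vt_n(X^n+q^n).
\]

\emph{Verification.} By \eqref{eq:frames}, the fields $X^n+q^n$ that are active at a given point differ from each other by $\la1$. The same holds for the fields $\nabla H^n$. Since $\sum_n\partial_a\vt_n=0$, we get $|\partial_ay|\la R^{-0.01}$. Also $|y-X|\la R^{0.34}$.

Write $\equiv$ for equality up to a field of size $\la1$. Using \eqref{eq:gam} and $\sum_n\nabla\vt_n=0$,
\begin{align*}
(\partial_t-\Delta)H&\equiv-K\xi_\eps+\sum_n\vt_n\Big[n\cdot\nabla H^n+b\big((X^n+q^n)^2-\cc_0\big)+(2ab-n)(X^n+q^n)\Big]\\
&\equiv-K\xi_\eps+b(y^2-\cc_0+2ay)+\sum_n\big[n\cdot\nabla(\vt_nH^n)-n\,\nabla\cdot(\vt_nH^n)\big].
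\end{align*}
The second line uses $|\gamma||\nabla\gamma|\le1$, and that the variance of $X^n+q^n$ under the weights $\vt_n$ is $\la1$. The last sum is divergence free. Taking the divergence gives the equation for $y$, with $|G^a|\la1$. In the original variables, $|G^a|\la M^{3/2}\asymp R^{1.95}$, $|H|\la M^{-1/2}$ and $|y-X|\la R^{0.99}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peak}]
Assume \eqref{eq:smallb}, and put $z=z^a=u-a-y^a$. Since $\nabla\cdot b=\mfm-z-a-y^a$,
\[
(\partial_t-\Delta)z=\nabla\cdot\big(b(u+a+y^a)z+\tilde G\big)-a^2z-a^2\big(a-\mfm+y^a-\nabla\cdot H^a\big),
\]
where $\tilde G=G-G^a-a^2H^a+(\cc_0-C_\eps+c_\eps|b|^2)b$. We have $|\tilde G|\lesssim R^{1.96}$, and the last bracket in the equation is at least $R/4$. All fluxes are bounded, so $z$ lies in the energy class.

Let $\Phi$ be smooth and convex, with $\Phi=0$ on $(-\infty,0]$, $\Phi'=1$ on $[\iota,\infty)$ and $\Phi''\le2/\iota$. Testing with $\Phi'(z)$ gives
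\[
\frac{\mathrm d}{\mathrm dt}\int\Phi(z)\le\int\Phi''(z)\Big(|b(u+a+y^a)|^2z^2+CR^{3.92}\Big)-\frac{R^3}{16}\int\Phi'(z).
\]
The term containing $z^2$ vanishes as $\iota\to0$.

We have $\partial_az^a\in[-3/2,-1/2]$ and $z^{3R}<0$. Let $\mathsf h(s,x)$ be the length of the interval $\{a\in[R/2,3R]:z^a(s,x)>0\}$. For $p\ge1$, put
\[
\mathcal V=\int_{\T^d}\int_{R/2}^{3R}(a-R/2)^p\,z^a_+\dd a\dd x\asymp_p\int\mathsf h^{p+2}.
\]
Multiply the entropy inequality by $(a-R/2)^p$, integrate in $a$, and let $\iota\to0$. By Young's inequality and $\mathsf h\le3R$,
\[
\mathcal V'\le CR^{3.92}\int\mathsf h^p-cR^3\int\mathsf h^{p+1}\le-c'R^2\mathcal V+C'R^{3+0.92(p+1)}.
\]
Since $R^2|I|=R^{0.001}/2$, we conclude that $\int\mathsf h_t^{p+2}\lesssim_pR^{1+0.92(p+1)}$. On the other hand, $\max w_t=R$ and \eqref{eq:hol} imply that $\mathsf h_t\ge R/4$ on a ball of radius $\eps^4$. As $R\ge\eps^{-\delta_0}$, this is a contradiction once $0.08\,p\,\delta_0>13$.
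\end{proof}

\subsection{The Coulomb Energy}
Let $\varphi(t)=(t-s_0)^{100}$, and define
\[
\mathcal G=\int_{s_0}^{s_1}\varphi\,\frac{\|g_t\|_\infty^5}{\sR}\dd t,\qquad\mathcal E=1+\int_{s_0}^{s_1}\varphi\,\sR^{2.15}\dd t .
\]

\begin{proposition}\label{prop:coul}
We have $\mathcal G\la\mathcal E$.
\end{proposition}

The energy $E=\frac12\|g\|_{L^2}^2$ satisfies $E'=-\|w-\mfm\|_{L^2}^2-\int g\cdot J$ and $E\lesssim\sR^2$. By Young's inequality,
\begin{equation}\label{eq:energy}
\iint\varphi\,g\cdot J\le\int\varphi'E\lesssim\mathcal E .
\end{equation}
We need a lower bound for the left-hand side. The times $t\le s_0+3\eps^{1/5}$, where $\varphi\lesssim\eps^{20}$, contribute $O(1)$ to all integrals in this subsection, and we ignore them.

\begin{lemma}\label{lem:boch}
If $g$ is a $C^1$ gradient field on $\T^d$ with $d\le3$, then $\|g\|_\infty^5\lesssim\|\nabla g\|_\infty\int|g|^2(\nabla\cdot g)^2$.
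\end{lemma}
\begin{proof}
We may assume that $g$ is smooth. Since $\nabla g$ is symmetric, integration by parts gives
\[
\int|g|^2\big(|\nabla g|^2-(\nabla\cdot g)^2\big)=-2\int\big(|\nabla g\,g|^2-(g\cdot\nabla g\,g)\nabla\cdot g\big)\le\frac12\int|g|^2(\nabla\cdot g)^2 .
\]
The field $g$ has mean zero, and $|p-q|^2\le2\,\big||p|p-|q|q\big|$ for vectors $p,q$. The Sobolev--Poincar\'e inequality for $|g|g$ therefore gives $\|g\|_{L^{12}}^4\lesssim\int|g|^2|\nabla g|^2$. Finally, $|g|\ge\|g\|_\infty/2$ on a ball of radius comparable to $\|g\|_\infty/\|\nabla g\|_\infty\lesssim1$.
\end{proof}

For $d=2$, the bounds $|X|+|W|+|V|\la1$ and Young's inequality give
\[
\int g\cdot J\ge\frac12\int|g|^2w^2-\sR^{2.1}.
\]
Proposition~\ref{prop:coul} then follows from \eqref{eq:energy}, \eqref{eq:dtg} and Lemma~\ref{lem:boch}. For the rest of this subsection, $d=3$.

\paragraph{Cells.} At admissible times, define
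\[
\sB=\|g_t\|_\infty+\sR^{0.63},\qquad\lambda=|g|+\sR^{0.04},\qquad\sL^{-1}=\lambda^2+\sR^{1.01}(\sB/\lambda)^{1/2}.
\]
Then $\sR^{1.01}\le\sL^{-1}\lesssim\sR^2$. By \eqref{eq:osc}, on a parabolic ball of radius $C\sL$,
\begin{equation}\label{eq:osc2}
\operatorname{osc}g\la\sR^{-0.02}\lambda .
\end{equation}
Hence $\lambda$, $\sB$, $\sR$, $\sL$ and $\varphi$ are constant up to a factor $2$ on such balls. By \eqref{eq:dtg}, the same is true on spatial balls of radius $C/\sR$.

A \emph{cell} $Q$ has a dyadic size $\ell$ and a centre in $\frac{\ell^2}{16}\Z\times\frac\ell{16}\Z^3$. In coordinates $z=(t,x)$ that are centred there and rescaled by $1/\ell$, it is the set $[-1,1]\times[-\frac12,\frac12)^3$. We always discard times after $s_1$.

We select $Q$ if the ball $\{|z|\le1/16\}$ contains a point $z_Q$ with time at least $s_0+2\eps^{1/5}$ and $\ell\le\sL(z_Q)<2\ell$. These balls cover all such times. The selected cells have bounded overlap, and overlapping cells have comparable sizes. For a large constant $k$, fixed below, put
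\[
\phi_Q=(1-64|z|^2)_+^k,\qquad\psi_Q=\phi_Q\Big/\sum_{Q'\text{ selected}}\phi_{Q'} .
\]
We now drop the cells that meet $\{t\le s_0+2\eps^{1/5}\}$. For the remaining cells, the denominator is comparable to $1$ and has bounded rescaled derivatives of first and second order. Their weights $\psi_Q$ sum to $1$ for $t\ge s_0+3\eps^{1/5}$.

Write $\xi$ as a white noise $\xi^\circ$ minus its spatial mean. Restrict $\xi^\circ$ to the spatial cube of $Q$, rescale it, and regard it as a white noise on the unit torus. Let $\bX^Q$ be the enhanced noise built from its mean-free part, mollified at scale $\eps/\ell$. Let $\varsigma_Q$ be the time integral of its mean, started at time $-1$. Using the time interval $[-1,1]$, put
\[
\Lambda_Q=2+\|\bX^Q\|+\sup|\varsigma_Q| .
\]
By Proposition~\ref{prop:noise}, all moments of $\Lambda_Q$ are bounded uniformly.

For a fixed size and time index, the variables $\Lambda_Q$ belonging to disjoint cubes are independent. A spatial cube of side $\ell^{0.999}$ contains $\asymp\ell^{-0.003}$ cells of that size and time index. Fix an exponent $C$. Rosenthal's inequality and a union bound show that, w.o.p., the average of $\Lambda_Q^C$ over each such grid cube is bounded by a constant, for all $\ell\in[\eps^{1/2},R_0^{-1}]$. Selected cells satisfy $\ell^{0.999}\le1/\sR$. Hence, for all $(t,x)$ under consideration,
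\begin{equation}\label{eq:lln}
\sR^3\int_{B(x,2/\sR)}\sum_{Q\text{ selected}}\mathbf 1_Q(t,x')\,\Lambda_Q^C\dd x'\lesssim1 .
\end{equation}

\begin{lemma}[Coercivity in a Cell]\label{lem:cell}
If $k$ is large enough, then for each remaining cell there is a function $v_Q$ on the support of $\psi_Q$ such that, in the original variables,
\begin{equation}\label{eq:cell}
\iint\varphi\psi_Q\,g\cdot J\ge c\iint\varphi\psi_Q\big(\lambda^2v_Q^2+\lambda^4\log\sR\big)-C\iint_Q\varphi\big(\lambda^2\sL^{-1}\Lambda_Q^C+\sR^{2.1}\big).
\end{equation}
Moreover, at each time and for every $f$ with $|f|+\ell|\nabla f|\le1$,
\begin{equation}\label{eq:cellb}
\Big|\int\psi_Qf\,(u-v_Q)\dd x\Big|\lesssim\ell^{5/2}\Lambda_Q .
\end{equation}
\end{lemma}
\begin{proof}
Rescale by $1/\ell$. In this proof $X,V,W,Y,Z$ and $\cc_0,\cc_1,\cc_2$ refer to $\bX^Q$, while the rescaled global fields are called $X^{\rm gl}$ and $V^{\rm gl}$. Put $R=\sR(z_Q)$, $\Lambda=\Lambda_Q$ and $\hat\lambda=\ell^{1/2}\lambda(z_Q)\le1$. Let $\beta$ be the rescaled value of $g(z_Q)$, so that $|\beta|\le\hat\lambda$.

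\emph{Step 1: freezing the drift.} On $\{|x|<0.4\}$, the rescaled noise equals the noise of the cell plus $\dot\varsigma$. Here $\varsigma$ is $\varsigma_Q$ minus the rescaled integral of the global mean, and $|\varsigma|\le\Lambda$ on our event. Thus $X^{\rm gl}-X-\varsigma$ solves the heat equation there.

By interior regularity, the spatial derivatives of $X^{\rm gl}-X$ are $\la1$ on $\{|x|\le0.35,\ t\ge-1/2\}$. The field $V^{\rm gl}-V$ is a gradient, has divergence $X-X^{\rm gl}$, and has size $\la\ell^{-1/2}$. Hence it is $\la\ell^{-1/2}$ in $C^2$ on $\{|x|\le0.3\}$.

Let $\vt$ be a spatial cut-off, equal to $1$ on $\{|x|\le1/4\}$ and supported in $\{|x|\le0.3\}$. Define
\[
h=\ell V+\vt\big(g-\beta+\ell(V^{\rm gl}-V)\big),\qquad y(t)=\int_{-1/2}^t\nabla\cdot P_{t-s}(h\prec W)_s\dd s .
\]
Then $b=\beta+h$ on $\{|x|\le1/4\}$. We have $\ell^{1/2}\le R^{-0.04}\hat\lambda$. Together with \eqref{eq:dtg}, \eqref{eq:osc2}, \eqref{eq:crude} and Lemma~\ref{lem:two}(ii), this gives
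\begin{equation}\label{eq:hsmall}
\|\vt(g-\beta)\|_{1+}+\|h\|_{1/2+}+\|h\succeq W\|_{-1/2+}+\|y\|_{0+}+\|Xy\|_{-1/2+}\la R^{-0.02}\hat\lambda .
\end{equation}
The factor $R^{-0.02}$ absorbs all losses from \eqref{eq:crude} in terms containing $h$ or $y$. For the other terms we must use $\Lambda$ instead, since we shall gain only a logarithm.

\emph{Step 2: the flux.} Put $\Upsilon=\beta\cdot Y$, $v=u-X-\Upsilon-y$ and $c'=-\cc_1-4\cc_2$. The function $v_Q$ is $v$ in the original variables. It satisfies $|v_Q|\la R$, and \eqref{eq:cellb} is immediate.

By Lemma~\ref{lem:sign} and \eqref{eq:crude}, $\ell C_\eps-\cc_0=O(1)$. Expanding $u^2$ on $\{|x|\le1/4\}$ gives
\begin{equation}\label{eq:cellJ}
J=(c_\eps-c')|\beta|^2\beta+bv^2+\beta W+2\beta(\beta\cdot Z)+h\prec W+\cN,
\end{equation}
where, with $b$ extended to the unit torus as $\beta+h$,
\begin{align*}
\cN&=2\beta(Xv-2\cc_2|\beta|^2)+\Theta v+F,\\
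\Theta&=2hX+2b(\Upsilon+y),\\
F&=\beta(\Upsilon^2-\cc_1|\beta|^2)+h\succeq W+2h(\beta\cdot Z)+2bXy+h\Upsilon^2+b(2\Upsilon y+y^2)+F_0 .
\end{align*}
Here $F_0=G+(\cc_0-\ell C_\eps)b+c_\eps(|b|^2b-|\beta|^2\beta)$, which is $O(\hat\lambda)$. By \eqref{eq:hsmall},
\begin{equation}\label{eq:TF}
\|\Theta\|_{-1/2+}+\|F\|_{-1/2+}\lesssim\hat\lambda\Lambda^C .
\end{equation}
Put $v_1=2\beta_i\beta_j\cJ_iZ_j$ and $\tilde v=v-v_1-\varsigma$. The first term of \eqref{eq:cellJ} is constant, so on $\{|x|<1/4\}$,
\[
(\partial_t-\Delta)\tilde v=\nabla\cdot(bv^2+\cN).
\]

\emph{Step 3: an interior estimate in $L^1$.} Write $\tn{\cdot}_s$ for the norm of $L^1_t\cB^s_1$. For $n\ge1$ let $U_n=\{1-64|z|^2>2^{-n}\}$. Let $\vt_n$ be a cut-off equal to $1$ on $U_n$ and supported in $U_{n+1}$, with derivatives of order $j$ bounded by $C2^{jn}$. Put
\[
\mathsf A_n=\hat\lambda^{-1}\tn{\vt_n\cN}_{-1/2-\kappa},\qquad\mathsf V_n=\|v^2\|_{L^1(U_{n+1})} .
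\]
We claim that, for all $\eta\in(0,1)$ and with $C$ independent of $k$,
\begin{equation}\label{eq:int}
\mathsf A_n\le\eta(\mathsf A_{n+1}+\mathsf V_n)+(2^n\Lambda/\eta)^C .
\end{equation}
Decompose $\vt_n\cN=2\beta(\vt_nv)\prec X+\cN^\sharp$, where
\[
\cN^\sharp=2\beta\big[(\vt_nv)\succ X+\Pi\big]+\Theta\vt_nv+\vt_nF,\qquad\Pi=(\vt_nv)\circ X-2\cc_2|\beta|^2\vt_n .
\]
Let $\mathsf Y=\tn{\vt_nv}_{1/2-3\kappa}+\tn\Pi_{-\kappa}$, which is finite by \eqref{eq:hol}. By \eqref{eq:bony} and \eqref{eq:TF},
\begin{equation}\label{eq:AY}
\mathsf A_n+\hat\lambda^{-1}\tn{\cN^\sharp}_{-1/2+}\le(2^n\Lambda)^C(1+\mathsf Y).
\end{equation}
For $\mu\ge1$, the function $\vt_n\tilde v$ vanishes for $t\le-1/8$ and satisfies
\begin{gather*}
(\partial_t-\Delta+\mu)(\vt_n\tilde v)=\nabla\cdot\big(2\beta(\vt_nv)\prec X+\cN^\sharp\big)+f,\\
f=\vt_n\nabla\cdot(bv^2)-\nabla\vt_n\cdot\vt_{n+1}\cN-2\nabla\vt_n\cdot\nabla\tilde v+(\partial_t\vt_n-\Delta\vt_n+\mu\vt_n)\tilde v .
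\end{gather*}
Moreover $\tn f_{-1}\lesssim2^{Cn}\big(\mathsf V_n+\mathsf A_{n+1}+\mu\mathsf V_n^{1/2}+\mu\Lambda\big)$.

We estimate $\mathsf Y$ by splitting $\vt_nv$ into $\vt_n(v_1+\varsigma)$ and the three Duhamel terms.
\begin{itemize}
\item The part $\vt_n(v_1+\varsigma)$, together with the counterterm in $\Pi$, contributes at most $(2^n\Lambda)^C$. This follows from \eqref{eq:com}, because $v_1\circ X-2\cc_2|\beta|^2$ is a combination of components of $\bX^Q$.
\item By \eqref{eq:schauder}, the terms $\nabla\cdot\cN^\sharp$ and $f$ are mapped into $L^1_t\cB_1^{1/2+2\kappa}$ with a factor $\mu^{-\kappa}$. Their resonance with $X$ is then classical.
\item The paraproduct term is mapped into $L^1_t\cB_1^{1/2-3\kappa}$ with norm $\lesssim\mu^{-\kappa}\Lambda\mathsf Y$. By Lemma~\ref{lem:two}(i), its resonance with $X$ is bounded by $C\Lambda^2\mathsf Y\int_0^1e^{-\mu r}r^{-1+\kappa/3}\dd r$.
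\end{itemize}
Together with \eqref{eq:AY}, these bounds give
\[
\mathsf Y\le(2^n\Lambda)^C\Big[\mu^{-\kappa/3}(\mathsf Y+\mathsf V_n+\mathsf A_{n+1})+\mu(1+\mathsf V_n^{1/2})\Big].
\]
Take $\mu$ to be a large power of $2^n\Lambda/\eta$, absorb $\mathsf Y$, and apply Young's inequality to $\mathsf V_n^{1/2}$. With \eqref{eq:AY}, this proves \eqref{eq:int}.

\emph{Step 4: conclusion.} Let $\Sigma=\sum_n2^{-(k-1)n}\mathsf A_n$, which is finite since $\cN$ is bounded. Apply \eqref{eq:int} with $\eta=\eta_02^{-n}$, and fix $k>2C+2$. We have $\sum_n2^{-kn}\mathsf V_n\lesssim_k\iint\phi_Qv^2$. For small $\eta_0$ we can absorb $\Sigma$, and we obtain
\[
\Sigma\lesssim\eta_0\iint\phi_Qv^2+(\Lambda/\eta_0)^C .
\]
Set $\vt_0=0$. The function $\psi_Q(\vt_n-\vt_{n-1})g$ has spatial Lipschitz norm $\lesssim\hat\lambda2^{-(k-1)n}$, and $\vt_{n+1}=1$ on its support. Summing over $n$ gives
\[
\Big|\iint\varphi\psi_Q\,g\cdot\cN\Big|\lesssim\varphi(z_Q)\hat\lambda^2\Sigma .
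\]
Since $\|\psi_Qg\|_{1+}\lesssim\hat\lambda$, the terms $\beta W$, $2\beta(\beta\cdot Z)$ and $h\prec W$ in \eqref{eq:cellJ} contribute at most $C\varphi(z_Q)\hat\lambda^2\Lambda$.

Finally, $\hat\lambda=|\beta|+\ell^{1/2}R^{0.04}$, so \eqref{eq:hsmall} gives
\[
g\cdot b\ge\tfrac14\hat\lambda^2-\ell R^{0.08},\qquad|\beta|^2\beta\cdot g\ge\tfrac1{16}\hat\lambda^4-\ell^2R^{0.16}.
\]
By Lemma~\ref{lem:sign}, $c_\eps-c'\asymp\log(1/\ell)\asymp\log R$. We fix $\eta_0$ small and return to the original variables. The two negative terms in the last display contribute at most $R^{2.1}$ per unit volume, since $|v_Q|\la R$. The rescaled cell has volume comparable to $1$, even if it is cut at $s_1$. This proves \eqref{eq:cell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coul} for $d=3$]
Put
\[
\mathcal D=\iint\varphi\lambda^2\sum_Q\psi_Qv_Q^2,\qquad\mathcal D_1=\iint\varphi\lambda^4,\qquad\mathcal D_2=\iint\varphi\lambda^2\sL^{-1}.
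\]
Summing \eqref{eq:cell} over the cells and using \eqref{eq:lln} and \eqref{eq:energy}, we get
\begin{equation}\label{eq:D1}
\mathcal D+(\log R_0)\,\mathcal D_1\lesssim\mathcal D_2+\mathcal E .
\end{equation}
Young's inequality and $\sB\ge\sR^{0.63}$ give
\[
\lambda^2\sL^{-1}\le2\lambda^4+\sR^{1.616}\sB^{0.8}\le2\lambda^4+\sB^5\sR^{-1.03}.
\]
Therefore
\begin{equation}\label{eq:D2}
\mathcal D_2\lesssim\mathcal D_1+R_0^{-0.03}\mathcal G+\mathcal E .
\end{equation}
At a fixed time, let $\tilde w=\varrho_{1/\sR}*w$ and $\tilde g=K\tilde w$. Then $|\tilde g-g|\la1$, $|\nabla\tilde g|\la\sR$ and $|\varrho_{1/\sR}*X|^2\la\sR$. Write
\[
w=\sum_Q\psi_Qv_Q+\sum_Q\psi_Q(u-v_Q)-X .
\]
Jensen's inequality, \eqref{eq:cellb} and \eqref{eq:lln} give
\[
\tilde w(x)^2\lesssim\sR^3\int_{B(x,1/\sR)}\sum_Q\psi_Qv_Q^2+\sL(x)^{-1}.
\]
We have $|\tilde g|\le2\lambda$ and $\nabla\cdot\tilde g=\mfm-\tilde w$. Applying Lemma~\ref{lem:boch} to $\tilde g$ yields
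\begin{equation}\label{eq:D3}
\mathcal G\la\mathcal D+\mathcal D_2+\mathcal E .
\end{equation}
By \eqref{eq:D2} and \eqref{eq:D3}, $\mathcal D_2\lesssim\mathcal D_1+R_0^{-0.02}\mathcal D+\mathcal E$. Since $\log R_0\to\infty$ as $\eps\to0$, \eqref{eq:D1} now gives $\mathcal D+\mathcal D_1+\mathcal D_2\lesssim\mathcal E$. The proposition follows from \eqref{eq:D3}.
\end{proof}

\subsection{Proof of the A Priori Bound}
\begin{proof}[Proof of Theorem~\ref{th:ap}]
Let $t\in(s_0,s_1]$. If the minimum defining $\tau(t)$ is attained by one of the first two terms, then $\varphi(t)\sR(t)^{2.18}\lesssim R_0^3$.

Otherwise $\tau(t)=|t-s|+\|w_s\|_\infty^{-1.999}$ for some $s$. Since $\tau$ is $1$-Lipschitz, $s$ is a contact time. For $s'\in[s-2\tau(s)/3,s]$ we have $\varphi(s')\gtrsim\varphi(t)$ and $|t-s'|+\tau(s')\lesssim\tau(t)$. Proposition~\ref{prop:peak} therefore gives
\[
\varphi(t)\sR(t)^{2.18}\lesssim\int_{s_0}^{s_1}\varphi(s')\,\frac{\|g_{s'}\|_\infty^5}{\sR(s')^{1.199}}\,\big(|t-s'|+\tau(s')\big)^{-2.18/1.999}\dd s' .
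\]
The integral in $t$ of the last factor is $\lesssim\sR(s')^{0.181}$. Integrating in $t$ and using Proposition~\ref{prop:coul}, we obtain
\[
\int\varphi\,\sR^{2.18}\lesssim R_0^3+\mathcal G\lesssim R_0^3+R_0^{0.01}\int\varphi\,\sR^{2.15}.
\]
Since $\sR\ge R_0$, the last term can be absorbed. Restricting the integral on the left to $[t-\tau(t)/2,t]$ gives $\varphi(t)\sR(t)^{0.181}\lesssim R_0^3$. This implies the stated bound.
\end{proof}

\subsection{Removing the Regularisation}\label{sec:transfer}
We return to the value of $\kappa$ fixed in Section~\ref{sec:lwp}, and use the time interval $[0,3]$ in $\|\bX\|$. Put $\theta=1/2400$ and $C_1=600(C_0+1)+1$.

\begin{lemma}\label{lem:halve}
For large $L$ there is an event $\Omega_L$, with $\mathbb P(\Omega_L^c)=O(L^{-n})$ for all $n$, on which the following holds. If $s\in[0,1]$ and $\|w_s\|_\alpha\le L$, then the solution of the renormalised equation exists on $[s,s+L^{-\theta}]$. It satisfies $\|w\|_\alpha\le L^{C_1}$ on that interval, and $\|w_{s+L^{-\theta}}\|_\alpha\le L/2$.
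\end{lemma}
\begin{proof}
Let $\sigma=L^{-C_0(C_1+1)}$ and $\eps=L^{-C_2}$, with $C_2$ so large that $\eps^{\delta_1}\le\sigma^2$ and $\eps^{1/30}\le\sigma$. Let $\Omega_L$ be the event on which Theorem~\ref{th:ap} holds with $R_0=L^\theta$, and
\[
\|\bX\|+\|\bX_\eps\|\le L,\qquad\|\bX-\bX_\eps\|\le\eps^{\delta_1},\qquad\|Y_\eps\|_\infty\le\eps^{-1/100}.
\]
Put $t_k=s+k\sigma$. Let $w'$ solve \eqref{eq:w} with $w'_s=w_s$ and with the force
\[
e_t=\sigma^{-1}P_{t-t_k}(w_{t_k}-w'_{t_k})\quad\text{on }[t_k,t_{k+1}).
\]
We show by induction on $k$ that $\|w\|_\alpha\le L^{C_1}$ and $\|w_{t_k}-w'_{t_k}\|_\alpha\le2\eps^{\delta_1}$, up to time $s+L^{-\theta}$.

Suppose this holds up to $t_k$. By Proposition~\ref{prop:lwp} and \eqref{eq:steer}, both solutions extend to $t_{k+1}$. The bound on their difference propagates, and $\|w-w'\|_\alpha\le5\eps^{\delta_1}$ on $[s,t_{k+1}]$. The force equals $\nabla\cdot G$ with $G=-Ke$, and $\|G\|_\infty\lesssim\eps^{\delta_1}/\sigma\le\sigma$.

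For $t\in[s+\sigma,t_{k+1}]$, apply \eqref{eq:loc} to $w'$ on $[t-\sigma,t]$. This gives $\|w_t'\|_\infty\lesssim\sigma^{-1}\eps^{-1/100}\ll\eps^{-1/10}$. Theorem~\ref{th:ap} therefore applies with $s_0=s+\sigma$, and
\[
\|w_t\|_\alpha\lesssim1+\big(L^\theta/(t-s-\sigma)\big)^{600}.
\]
For $t\ge s+L^{-C_0}$ this implies $\|w_t\|_\alpha\le L^{C_1}$. For earlier times, Proposition~\ref{prop:lwp} gives $\|w_t\|_\alpha\lesssim L$. This closes the induction. At $t=s+L^{-\theta}$, the last display gives $\|w_t\|_\alpha\lesssim L^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gwp}]
Let $L_*$ be the smallest large dyadic number such that $\Omega_L$ holds for all dyadic $L\ge L_*$. It has moments of all orders. Given $t\in(0,1]$, choose a dyadic $L_t\ge L_*$ with
\[
\sum_{L>L_t\text{ dyadic}}L^{-\theta}\le t,\qquad L_t\lesssim L_*+t^{-1/\theta}.
\]
Whatever the initial datum, repeated use of Lemma~\ref{lem:halve} brings $\|w\|_\alpha$ down to $L_t$ by time $t$. Applying the lemma repeatedly at level $L_t$ then shows that the solution exists up to time $1$, with $\|w_t\|_\alpha\le L_t^{C_1}$.

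By stationarity of $\bX$, the same argument applies on every interval $[s,s+1]$. This proves global existence and \eqref{eq:cdfi} with $C_*=C_1/\theta$. Uniqueness and convergence of $u_\eps$ were shown in Section~\ref{sec:lwp}.
\end{proof}

\section{Invariant Measure}\label{sec:inv}
The solution on $[s,t]$ is a function of $u_s$ and of the noise on $[s,t]$. Hence $u$ is a Markov process, and we denote its transition kernel by $\mathsf P_t$. It is enough to couple solutions that start in a bounded set.

\begin{lemma}\label{lem:couple}
For every $L$ there is $\eta>0$ such that
\[
\|\mathsf P_1(\zeta,\cdot)-\mathsf P_1(\zeta',\cdot)\|_{\mathrm{TV}}\le1-\eta\qquad\text{whenever }\|\zeta\|_\alpha,\|\zeta'\|_\alpha\le L .
\]
\end{lemma}
\begin{proof}
Increase $L$ so that the event $\mathcal A=\{\|\bX\|\le L\}$ has probability at least $3/4$. Let $\sigma_k=2^{-k}\sigma_0$, with $\sigma_0$ small depending on $L$. Put $t_k=\sum_{j<k}\sigma_j$ and $T=2\sigma_0\le1$.

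Let $u=u(\zeta)$. Let $u'$ be the solution started from $\zeta'$ and driven by $\xi+e$, where $e$ is defined recursively by
\[
e_t=\sigma_k^{-1}P_{t-t_k}D_k\,\mathbf 1_{\{\|D_k\|_\alpha\le2L\cdot4^{-k}\}},\qquad D_k=u_{t_k}-u'_{t_k},\qquad t\in[t_k,t_{k+1}).
\]
The force $e$ is adapted and mean-free. It obeys the deterministic bound
\[
\int_0^T\|e_t\|_{L^2}^2\dd t\lesssim\sum_k\sigma_k^{-2}L^216^{-k}<\infty .
\]
By Girsanov's theorem, $\xi+e$ has the law of $\xi$ under an equivalent measure $\mathbb Q=\mathcal Z\,\mathbb P$, and $\E\mathcal Z^{-1}\le C(L)$. In particular $u'$ is well defined, and $u'_T$ has law $\mathsf P_T(\zeta',\cdot)$ under $\mathbb Q$.

On $\mathcal A$, the remainder $u'-X$ is the local solution of Proposition~\ref{prop:lwp} with noise $\bX$ and force $e$. Indeed, both are limits of the solutions of \eqref{eq:w} with force $\varrho_\eps*e$, and $\varrho_\eps*e\to e$ uniformly in $\cC^\alpha$. By \eqref{eq:steer}, $\|D_{k+1}\|_\alpha\le\frac14\|D_k\|_\alpha$ on $\mathcal A$. So the indicator always equals $1$ there, and $u_T=u'_T$.

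Choose $\eta\in(0,1/2)$ with $\mathbb P(\mathcal Z<2\eta)\le1/4$. Both $\mathsf P_T(\zeta,\cdot)$ and $\mathsf P_T(\zeta',\cdot)$ dominate the measure
\[
2\eta\,\mathbb P\big(u_T\in\cdot\,,\ \mathcal A,\ \mathcal Z\ge2\eta\big),
\]
which has mass at least $\eta$. The total variation distance does not increase between times $T$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:erg}]
By \eqref{eq:cdfi}, there is $L$ such that $\mathbb P(\|u_1(\zeta)\|_\alpha\le L)\ge1/2$ for all $\zeta$. With Lemma~\ref{lem:couple}, this gives
\[
\sup_{\zeta,\zeta'}\|\mathsf P_2(\zeta,\cdot)-\mathsf P_2(\zeta',\cdot)\|_{\mathrm{TV}}\le1-\eta/4 .
\]
Thus $\mathsf P_2$ is a strict contraction on probability measures in total variation. Its unique fixed point $\nu$ is invariant for every $\mathsf P_t$, because $\mathsf P_t$ commutes with $\mathsf P_2$. Exponential convergence follows by iteration. The moment bounds follow from invariance and \eqref{eq:cdfi}.
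\end{proof}

\appendix
\section{H\"older--Besov Spaces on $\T^d$}\label{app:A}
The estimates \eqref{eq:bony}--\eqref{eq:schauder} are standard; see \cite[Ch.~2]{BCD}, \cite[Sec.~2]{GIP} and \cite[App.~A]{MW}. They hold uniformly on tori of side at least $1$. In multilinear estimates, $1/p=\sum_i1/p_i$.

Bony's estimates are
\begin{equation}\label{eq:bony}
\begin{gathered}
\|f\prec g\|_{\beta,p}\lesssim\|f\|_{L^{p_1}}\|g\|_{\beta,p_2},\qquad\|f\prec g\|_{\gamma+\beta,p}\lesssim\|f\|_{\gamma,p_1}\|g\|_{\beta,p_2}\quad(\gamma<0),\\
\|f\circ g\|_{\gamma+\beta,p}\lesssim\|f\|_{\gamma,p_1}\|g\|_{\beta,p_2}\quad(\gamma+\beta>0).
\end{gathered}
\end{equation}
The commutator $\com(f,g,h)=(f\prec g)\circ h-f(g\circ h)$ extends continuously when $\gamma\in(0,1)$ and $\beta+\beta'<0<\gamma+\beta+\beta'$, with
\begin{equation}\label{eq:com}
\|\com(f,g,h)\|_{\gamma+\beta+\beta',p}\lesssim\|f\|_{\gamma,p_1}\|g\|_{\beta,p_2}\|h\|_{\beta',p_3}.
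\end{equation}
Bony's decomposition gives the Leibniz rule
\begin{equation}\label{eq:leib}
(fg)\circ h=f(g\circ h)+g(f\circ h)+\com(f,g,h)+\com(g,f,h)+(f\circ g)\circ h .
\end{equation}
Let $\gamma\in(0,1)$, $r\le1$ and $s\ge\gamma+\beta-1$. Applying \cite[Lem.~2.97]{BCD} block by block gives
\begin{equation}\label{eq:mult}
r^{(s+1-\gamma-\beta)/2}\|[\nabla P_r,f\prec]g\|_{s,p}+\|[K,f\prec]g\|_{\gamma+\beta+1,p}\lesssim\|f\|_{\gamma,p_1}\|g\|_{\beta,p_2}.
\end{equation}
For $r\le1$ and $\gamma\ge0$, with $\gamma\le2$ in the second bound,
\begin{equation}\label{eq:heat}
\|P_rf\|_{\beta+\gamma,p}\lesssim r^{-\gamma/2}\|f\|_{\beta,p},\qquad\|(P_r-1)f\|_{\beta-\gamma,p}\lesssim r^{\gamma/2}\|f\|_{\beta,p}.
\end{equation}
If $(\partial_t-\Delta+\mu)y=f$ with zero initial data and $\mu\ge1$, then for $\theta\in[0,1]$,
\begin{equation}\label{eq:schauder}
\|y\|_{L^q_t\cB_p^{\beta+2-2\theta}}\lesssim\mu^{-\theta}\|f\|_{L^q_t\cB^\beta_p},
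\end{equation}
where $q\in\{1,\infty\}$, and $\theta>0$ if $q=1$.

\begin{lemma}\label{lem:time}
Let $\gamma\in(0,1)$ and $\beta+1<s<\beta+1+\gamma$.
\begin{enumerate}
\item[(i)] Let $\gamma'\ge\gamma/2$ and $0\le\eta<1-\gamma'$. Suppose that, for $0<t'<t\le1$,
\[
\|f_t\|_\gamma\le t^{-\eta},\qquad\|f_t-f_{t'}\|_\infty\le(t')^{-\eta}\big((t-t')/t'\big)^{\gamma'},\qquad\|\Theta_t\|_\beta+\|(\cJ\Theta)_0\|_{\beta+1}\le1 .
\]
Then $\|\cJ^0(f\prec\Theta)_t-f_t\prec(\cJ\Theta)_t\|_s\lesssim t^{-\eta-(s-\beta-1)/2}$.
\item[(ii)] Suppose that $f$ is bounded in $\cB^\gamma_{p_1}$ and $\gamma/2$-H\"older continuous in $L^{p_1}$, and that $\Theta$ is bounded in $\cB^\beta_{p_2}$. Then $\cJ(f\prec\Theta)-f\prec\cJ\Theta$ is bounded in $\cB^s_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expression in (i) equals
\[
\int_0^t\Big([\nabla P_{t-t'},f_t\prec]\Theta_{t'}+\nabla P_{t-t'}\big((f_{t'}-f_t)\prec\Theta_{t'}\big)\Big)\dd t'-f_t\prec P_t(\cJ\Theta)_0 .
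\]
Apply \eqref{eq:mult}, \eqref{eq:bony} and \eqref{eq:heat}. For (ii), the integral starts at $-\infty$ and the last term is absent. Time lags larger than $1$ give smooth, exponentially decaying contributions.
\end{proof}

\section{Regularity of the Enhanced Noise}\label{app:B}
\begin{proof}[Proof of Proposition~\ref{prop:noise}]
For $d=2$, the fields $X$ and $W$ converge in $C_t\cC^{-\kappa}$ for every $\kappa>0$, with all moments and at a polynomial rate; see \cite{DPD,TW}. All other objects are then defined by \eqref{eq:bony} and \eqref{eq:heat}.

Let $d=3$. We use the Gaussian Poincar\'e inequality \cite{Pi},
\[
\|\Phi-\E\Phi\|_{L^q(\Omega)}\lesssim_q\Big\|\sup_{\|h\|_{L^2}\le1}|\dot\Phi|\Big\|_{L^q(\Omega)},
\]
where the dot denotes the derivative with respect to $\xi$ in the direction $h\in L^2(\R\times\T^3)$. We apply it to $\Phi=\Delta_j\Xi_t(x)$. For a centred object, it is then enough to bound $\dot\Xi_t$ in $\cC^{|\Xi|-\kappa}$ for every $\kappa>0$. Besov embedding turns the resulting bounds on the blocks into moment bounds for $\Xi_t$.

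Write $O_p(s)$ for a term whose norm in $\cB_p^{s-\kappa}$ is bounded, for every $\kappa>0$ and uniformly in $h$, by a random variable whose moments are bounded uniformly in $\eps$ and $t$. We use the embeddings
\[
O_2(s+1)\subset O_6(s)\subset O_\infty(s-\tfrac12).
\]
In the integrals defining $\cJ$, lags larger than $1$ give smooth terms that are summable by stationarity. Each step below uses only objects that have already been bounded.

\emph{1. The objects $X$, $V$, $W$, $Y$.} Let $\eta=\dot X$. The energy estimate gives $\|\eta_t\|_{H^1}\lesssim1$ and $\|\eta_t-\eta_s\|_{L^2}\lesssim|t-s|^{1/2}$. In particular $\eta\in L^6\cap\cC^{-1/2}$, which bounds $X$ and $V$. The derivative $\dot V=K\eta$ is $O_2(2)$. It is $1/2$-H\"older in time with values in $L^6$, and $1/4$-H\"older with values in $L^\infty$. Hence $V$ is H\"older continuous in time with every exponent below $1/4$. Next,
\[
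\dot W=2\eta\prec X+O_2(\tfrac12)=O_6(-\tfrac12).
\]
This bounds $W$ and $Y$, and gives $\dot Y=O_6(\frac12)$.

\emph{2. Classical resonances.} By \eqref{eq:bony}, the derivative of $V\circ X$ is $O_2(\frac32)$. The derivatives of $Y_i\circ Y_j$ and $K_iY_j\circ W$ are $O_6(\frac12)$. The paraproducts in $Y_iY_j$ are $O_\infty(0)$.

Let $r=t-s$. By \eqref{eq:heat}, $\dot T^X_{s,t}$ is bounded in $\cB_2^{3/2-\kappa}$ with a factor $r^{-1+\kappa'}$, for any $\kappa'<\kappa/2$. This bounds $T^X$.

\emph{3. The objects $V\circ W$, $T^W$, $Z$.} By \eqref{eq:com},
\[
\dot V\circ W+V\circ\dot W=2\eta\,(V\circ X)+O_2(1)=O_6(0).
\]
By the proof of Lemma~\ref{lem:two}(i),
\[
\nabla P_r\dot W_s\circ X_t=2\eta_sT^X_{s,t}+O_2(1)=O_6(0),
\]
and $\nabla P_rW_s\circ\eta_t=O_2(1)$. In both cases the time factor is as in Step~2. This bounds $V\circ W$ and $T^W$. Integrating in $r$ bounds $Y\circ X$, hence $Z$ and $\cJ Z$. It also gives $\dot Y\circ X=O_6(0)$, so that
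\[
\dot Z=\dot Y\prec X+O_6(0).
\]

\emph{4. Resonances with $Z$.} The product of an $O_6(\frac12)$ term and an $O_\infty(0)$ term is $O_\infty(0)$. By \eqref{eq:com} and Lemma~\ref{lem:two}(i),
\[
V\circ\dot Z=\dot Y(V\circ X)+O_6(\tfrac12),\qquad\cJ\dot Z\circ X=\int_{t-1}^t\dot Y_sT^X_{s,t}\dd s+O_6(\tfrac12).
\]
Both expressions are $O_\infty(0)$. So are $\dot V\circ Z$ and $\cJ Z\circ\eta$.

\emph{5. The object $S$.} Write
\[
S=\big[\cJ\cdot(V\prec W)-V_j\prec Y_j\big]+\cJ\cdot(V\succeq W)-V_j\succeq Y_j .
\]
Lemma~\ref{lem:time}(ii) gives $S=O_\infty(\frac12)$. We now differentiate, applying that lemma to the pairs $(\dot V,W)$ and $(V,\dot W)$. By Steps~1 and~3, $\dot V\succeq W+V\succeq\dot W=O_6(0)$. Therefore
\[
\dot S=-\dot Y_j\prec V_j+O_6(1),\qquad\dot S\circ X=-\dot Y_j(V_j\circ X)+O_6(\tfrac12)=O_\infty(0).
\]
Also $S\circ\eta=O_2(\frac32)$. This completes the bounds at fixed times.

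\emph{6. Differences.} Replacing $\eps$ by $\eps'\in(0,\eps)$ changes $X$ and $\eta$ by $O(\eps^{\kappa'})$, at the cost of $\kappa'$ derivatives. A time shift by $t'$ changes them by $O(|t'|^{\kappa'/2})$ at the same cost. All the estimates above are multilinear and have strict inequalities in their hypotheses. Differences of centred objects are centred. By telescoping, and by induction along Steps 1--5, the differences of all objects gain the same factors, at the cost of $C\kappa'$ derivatives.

For the two-time objects we shift the two time arguments separately, on each dyadic range of $t-s$. We use the margin between $\kappa/2$ and $\kappa/3$ to sum over these ranges. Kolmogorov's criterion now gives the suprema in time, and the Cauchy estimate in $\eps$ gives the limit with a polynomial rate.

Finally, for $X$, $W$, $V\circ W$ and $T^W$ we used only stationarity, symmetry and the bound $\|\eta_t\|_{H^1}\lesssim1$. These hold uniformly in the mass $M$.
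\end{proof}

\end{document}
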